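\documentclass[11pt]{amsart}
\usepackage[vmargin=1in,hmargin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\HI}{\mathcal{HI}}
\newcommand{\HK}{\mathcal{HK}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\cre}{\operatorname{cr}}
\newcommand{\La}{{\textstyle\bigwedge}}

\title[The second integral homology of the Torelli group]{The Birman--Craggs--Johnson homomorphism and the second integral homology of the Torelli group}
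\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the second integral homology of the Torelli group in large genus $g$: exactly away from the prime $2$, and at the prime $2$ up to a finite group with $O(g^2)$ generators. The answer has a summand $(\Z/2)^{8\binom g3}$ that is invisible to the Johnson and Birman--Craggs--Johnson (BCJ) homomorphisms. We detect it with Stiefel--Whitney classes of index bundles. These classes also show that, in large genus, the BCJ homomorphism misses cohomology of the handlebody Torelli group and the handlebody Johnson kernel in each degree $\geq 2$, and that the stable mod $2$ cohomology ring of the Torelli group needs generators in infinitely many degrees.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Surface mapping class groups}
Write $\Sigma_g^1$ for a closed oriented genus $g$ surface with a distinguished disk, and $\Mod_g^1$ for its mapping class group relative to that disk. The \emph{Torelli group} $\I_g^1$ consists of the mapping classes acting trivially on $V_g:=H_1(\Sigma_g^1;\Z)$. For $g\geq3$, Johnson \cite{JohnsonIII} showed that two maps detect its abelianization $P_g$. One is the Johnson homomorphism $\tau\colon\I_g^1\to\La^3V_g$, with kernel the \emph{Johnson kernel} $\K_g^1$. The other is the Birman--Craggs--Johnson (BCJ) homomorphism \cite{BCJ}
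$$\sigma\colon\I_g^1\to B_3,$$
which identifies $H_1(\I_g^1;\F_2)$ with a space $B_3$ of Boolean polynomials.

Rational cohomology is now understood in large genus. Minahan--Putman \cite{MP} proved that cup products span $H^2(\I_g^1;\Q)$ for $g\geq6$. Gaifullin \cite{Gaifullin} proved that $H_k(\I_g^1;\Z)$ is finitely generated for $k\leq g-2$. Combined with work of Kupers--Randal-Williams \cite{KRW}, his results give a presentation of the rational cohomology ring in a stable range, where it is generated in degree one. Much less is known about torsion. Brendle--Farb \cite{BF} showed that cup products of BCJ classes span a subspace of $H^2(\I_g^1;\F_2)$ whose dimension has order $g^6$, and Vladimirov \cite{Vladimirov} studied the $2$-torsion coming from commuting separating twists.

\subsection{Handlebody groups}
Choose a handlebody bounded by $\Sigma_g^1$, and let $\mathcal H_g^1\subset\Mod_g^1$ be its mapping class group. Put $\HI_g^1:=\mathcal H_g^1\cap\I_g^1$ and $\HK_g^1:=\mathcal H_g^1\cap\K_g^1$. Holden \cite{Holden} computed the images of these groups under $\sigma$ and proved the analogues of the Brendle--Farb bounds for them.

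\subsection{Structure and main results}
The results of \cite{BF,Holden} are lower bounds. They leave open whether cup products of BCJ classes give \emph{all} of the mod $2$ cohomology, as the rational picture suggests. We show that they do not, for any of the four groups above. For $\I_g^1$ in degree two we also prove an asymptotically matching upper bound. Sections \ref{section:ab}--\ref{section:cycles} develop our tools, and Section \ref{section:SW} constructs the new classes. Sections \ref{section:relations}--\ref{section:final} prove the upper bound.

\subsection{The second homology group}
Let $\gamma_k$ denote the lower central series of $\I_g^1$. Abelianization and the commutator bracket give an exact sequence
$$H_2(\I_g^1;\Z)\to\La^2P_g\to\gamma_2/\gamma_3\to0.$$
Faes--Massuyeau--Sato \cite{FMS} computed $\gamma_2/\gamma_3$ and showed that it is free abelian. The remaining problem is to find the kernel of the first map.

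\begin{maintheorem}\label{thmA}
For $g\gg0$, there is a decomposition
$$H_2(\I_g^1;\Z)=(\Z/2)^{8\binom g3}\oplus M_g'$$
whose first summand maps to zero in $\La^2P_g$, and an exact sequence
$$0\to E_g\to M_g'\to\La^2P_g\to\gamma_2/\gamma_3\to0$$
in which $E_g$ is a finite $2$-group generated by $O(g^2)$ elements. Moreover, abelian cycles generate a subgroup of $H_2(\I_g^1;\Z)$ whose index is a power of $2$.
\end{maintheorem}

In particular, $H_2(\I_g^1;\Z)$ has no odd torsion, and $H_2(\I_g^1;\Z[\frac12])$ is exactly the kernel of the bracket on $\La^2(\La^3V_g)\otimes\Z[\frac12]$. At the prime $2$ we stop short of a complete calculation: we do not determine $E_g$, although we show that it needs at least $4\binom g2$ generators. Our proof gives no explicit bound on $g$.

\subsection{Cup products and second cohomology}
Theorem \ref{thmA} determines the mod $2$ Betti number, and the part of it that $\sigma$ sees, up to an error of order $g^2$.

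\begin{maintheorem}\label{thmB}
As $g\to\infty$, we have
$$\dim H^2(\I_g^1;\F_2)=\tfrac89g^6+\tfrac89g^4+2g^3+O(g^2),$$
and the cokernel of $\sigma^*\colon H^2(B_3;\F_2)\to H^2(\I_g^1;\F_2)$ has dimension $\frac43g^3+O(g^2)$.
\end{maintheorem}

\subsection{Classes not detected by the BCJ homomorphism}
The missing classes have analogues in every degree, and these survive restriction to the handlebody groups.

\begin{maintheorem}\label{thmC}
Let $n\geq2$. For $g\geq3n$, the cokernel of $\sigma^*\colon H^n(\sigma(G);\F_2)\to H^n(G;\F_2)$ has at least the following dimension:
$$\begin{array}{c|cccc}
G&\I_g^1&\HI_g^1&\K_g^1&\HK_g^1\\ \hline
\text{bound}&8\binom g3+4\binom g2&7\binom g3+3\binom g2&4\binom g2&3\binom g2
\end{array}$$
If $n$ is a power of $2$ and $g\gg0$, then all products of classes of positive degree together span a subspace of $H^n(\I_g^1;\F_2)$ of codimension at least $8\binom g3$.
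\end{maintheorem}

Thus, unlike its rational counterpart, the stable mod $2$ cohomology ring of the Torelli group is not generated in any bounded range of degrees.

\subsection{Methods and earlier work}
Our upper bound compares $\I_g^1$ with Putman's partial Torelli groups \cite{Putman}, whose stable homology is given by a theorem of Galatius--Randal-Williams \cite{GRW}. The idea of recovering the Torelli group from the stable homology of larger groups is used rationally in \cite{KRW}. Presenting a module of abelian cycles by orthogonal tuples of vectors goes back, also rationally, to \cite{MP}. The new torsion reflects a classical fact: in an infinite loop space, the Pontryagin square of $x\in\pi_1$ is the Hurewicz image of $\eta x$. A group similar in size to our new summand, namely $(\La^3V_g\oplus\La^2V_g)\otimes\Z/2$, occurs in work of Nozaki--Sato--Suzuki \cite{NSS} as a module of relations among homology cylinders.

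\section{Quadratic forms and the abelianization}\label{section:ab}

This section fixes notation and recalls Johnson's invariants in degrees one and two. Homology has integer coefficients unless we say otherwise, and $M_g:=H_2(\I_g^1)$.

\subsection{Surface homology}
Write $x\cdot y$ for the intersection form. Choose a standard basis $a_1,b_1,\dots,a_g,b_g$ of $V_g$ with $a_i\cdot b_i=1$, the $b_i$ being meridians of the handlebody. We call $a_i$ and $b_i$ the \emph{letters} of the $i$th handle, and we write $\HH$ for the lattice of one handle. A subscript $\infty$ denotes the direct limit under adding handles. A handle is \emph{fresh} if it does not occur in the finitely many vectors under discussion.

By a \emph{summand} we mean a unimodular sublattice; its genus is half its rank. A \emph{subsurface} is connected, has one boundary component, and misses the distinguished disk.

\subsection{Quadratic forms}
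Each $x\in V_g$ gives an evaluation function $\bar x$ on the set of quadratic forms $V_g/2\to\F_2$. These satisfy $\bar x^2=\bar x$ and $\overline{x+y}=\bar x+\bar y+x\cdot y$. The space $B_r$ of polynomials of degree at most $r$ in these functions has a basis of square-free monomials in the letters.

Let $q$ be the quadratic form vanishing on every letter. We also regard it as a spin structure \cite{JohnsonSpin}. Its stabilizer is denoted $\Theta_g\subset\Sp_{2g}(\Z)$. The function $\hat x:=\bar x+q(x)$ is additive in $x$.

\subsection{The abelianization}\label{section:P}
For $g\geq3$, the pair $(\tau,\sigma)$ identifies $P_g$ with the fiber product of $\La^3V_g$ and $B_3$ over $\La^3V_g/2\cong B_3/B_2$ \cite{JohnsonIII}. Define
$$Y(x,y,z):=(x\wedge y\wedge z,\ \hat x\hat y\hat z)\qquad\text{and}\qquad\epsilon:=(0,1).$$
The map $Y$ is trilinear and $\Theta_g$-equivariant. If $P_g'$ denotes the span of its values, then $P_g=P_g'\oplus\langle\epsilon\rangle$. The group $P_g'$ is the quotient of $V_g^{\otimes3}$ by antisymmetry under transpositions and the \emph{slide relation}
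$$Y(x,x,y)=Y(x,y,y).$$
Indeed, these relations leave one generator for each set of three letters and one generator of order two for each set of one or two letters, and these are independent in $P_g$. This is a form of the presentation in \cite{MM}.

\subsection{Surface bundles}
For $k\in\{1,2\}$, a class in $H_k(\I_g^1)$ is represented by a surface bundle $E$ over a closed oriented $k$-manifold, with a trivial disk subbundle. Up to homotopy, there is a unique map $E\to K(V_g,1)$ that is constant on the disks and induces the identity on $H_1$ of a fiber. The image of $[E]$ lies in $\La^{k+2}V_g$. For $k=1$ this is $\tau$. For $k=2$ we obtain Johnson's map (see \cite{CF})
$$\psi\colon M_g\to\La^4V_g.$$
It is equivariant and compatible with adding handles. Set $L_g:=\ker\psi$.

Commuting elements $y_1,\dots,y_n$ of a group determine an \emph{abelian cycle} $\{y_1,\dots,y_n\}$, the image of the fundamental class of the $n$-torus. We call an abelian cycle in $\I_g^1$ \emph{disjoint} if the $y_t$ are supported on disjoint subsurfaces. Let $\D_g\subset M_g$ be the span of the disjoint cycles.

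Let $S$ be a subsurface. Form $\Sigma'$ by replacing $S$ with a disk and deleting the distinguished disk, and let $U\Sigma'$ be its unit tangent bundle. Pushing $S$ gives a map $\pi_1(U\Sigma')\to\I_g^1$ whose image commutes with the Torelli group $\I(S)$. Taking abelian cycles, we get
$$\nu\colon H_1(\I(S))\otimes H_1(U\Sigma')\to M_g.$$
The next lemma is a variant of calculations in \cite{CF}.

\begin{lemma}\label{lemma:psi}
Let $g\geq4$.
\begin{enumerate}
\item We have $\D_g\subset L_g$.
\item If $\tilde x\in H_1(U\Sigma')$ projects to $x$, then $\psi(\nu(y\otimes\tilde x))=\pm\tau(y)\wedge x$.
\item The quotient of $\La^4V_g$ by the images of all abelian cycles is cyclic, with trivial action of $\Sp_{2g}(\Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), collapse the boundaries of the two subsurfaces in each fiber. The fundamental class becomes a sum of three classes. On each of them, the map to $K(V_g,1)$ factors through a complex of dimension at most three.

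For (2), collapse $\partial S$ in each fiber. The piece outside $S$ is pulled back from the pushing circle, so it contributes zero. The other piece is the product of that circle with the mapping torus of $y$. On it, the map to the torus $K(V_g,1)$ is the sum of the loop $x$ and the map defining $\tau(y)$.

By (2), every wedge of four letters involving at least three handles is the image of an abelian cycle supported on those handles. Apply $a_3\mapsto a_3+a_2$, $b_2\mapsto b_2-b_3$ to $a_1\wedge b_1\wedge a_3\wedge b_2$. This shows that $a_1\wedge b_1\wedge a_2\wedge b_2$ and $a_1\wedge b_1\wedge a_3\wedge b_3$ agree in the quotient. Hence the former generates the quotient. It is fixed by the transvection along $a_3$, whose conjugates generate $\Sp_{2g}(\Z)$.
\end{proof}

\section{Polynomial modules and stable homology}\label{section:poly}

Here we reduce questions about $M_g$ in large genus to calculations of coinvariants.

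\subsection{Polynomial modules}
An \emph{SI-module} \cite{PS} is a functor $X$ from unimodular symplectic lattices and isometric embeddings to abelian groups. We write $X_g:=X(V_g)$. Since mapping classes with disjoint supports commute, the groups defined above form SI-modules $P$ and $\D\subset L\subset M$. Define
$$\Delta X(V):=\operatorname{coker}\bigl(X(V)\to X(V\oplus\HH)\bigr).$$
Call $X$ \emph{negligible} if $X_g=0$ for $g\gg0$. Call $X$ \emph{polynomial of degree at most $d$} if $\Delta^{d+1}X$ is negligible and $X_g$ is a finitely generated group for $g\gg0$. For example, $P$ has degree three.

\begin{lemma}\label{lemma:poly}
Let $X$ be polynomial of degree at most $d$.
\begin{enumerate}
\item So are its submodules and quotients. In large genus, $\Delta$ is exact on polynomial modules.
\item For $g\gg0$, the group $X_g$ injects into $X_\infty$ and is generated by $O(g^d)$ elements.
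\item Let $R\subset\Q$ be a subring and $\Gamma\subset\Sp_\infty(\Z)$ a subgroup. Suppose that $\Delta^{e+1}X\otimes R$ is negligible and the $\Gamma$-coinvariants of $(\Delta^eX)_\infty\otimes R$ vanish. Then $\Delta^eX\otimes R$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Restrict to the embeddings that send handles to handles, and discard small genera. Then $X$ is a finitely generated FI-module. By \cite[Theorem A]{CEFN}, so is each subquotient $X'$, and hence so is each $\Delta^jX'$. In any such module, the kernels of the stabilization maps form a finitely generated submodule with zero transition maps, so they vanish in large genus. The snake lemma now gives (1), and induction on $d$ gives (2).

In (3), the stabilization maps of $\Delta^eX\otimes R$ are isomorphisms in large genus. The symplectic group of the last handle therefore acts trivially. Its conjugates generate, so the whole symplectic group acts trivially.
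\end{proof}

\subsection{Partial Torelli groups}\label{section:partial}
Declare some handles to be \emph{marked}, let $A$ be their span, and let $h\leq\infty$ be the number of unmarked handles. We consider two settings:
$$(\Gamma,MT)=(\Sp_{2h}(\Z),MTSO(2))\qquad\text{or}\qquad(\Gamma,MT)=(\Theta_h,MTSpin(2)).$$
In both, $MT$ is the Thom spectrum of the negative of the universal plane bundle. It has one cell in each even dimension $\geq-2$. Let $\Gamma$ act on the unmarked handles, and let $G(A)$ be its preimage in the mapping class group.

The space $BG(A)$ is a component of the moduli space of oriented (respectively, spin) surfaces with a $\pi_1$-surjective map to the torus $K(A,1)$. For $h=\infty$, the Pontryagin--Thom map
\begin{equation}\label{eq:GRW}
BG(A)\to\Omega_0^\infty\bigl(MT\wedge K(A,1)_+\bigr)
\end{equation}
is a homology isomorphism \cite[Theorem 1.5]{GRW}. In the oriented setting, the same holds in any fixed degree for $h\gg0$ \cite[Theorem A]{Putman}. Gluing on a fixed surface changes the Pontryagin--Thom map by a translation. Thus \eqref{eq:GRW} is compatible up to homotopy with adding marked handles.

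Now choose $d\geq1$ of the marked handles. Omitting subsets of these gives a $d$-dimensional cube of groups $G$. For a cube of abelian groups, let $\cre$ be the quotient of the last vertex by the images of the others. Let $W_j\subset\La^jA$ be spanned by the wedges of letters that involve all $d$ chosen handles. Below, $\Delta^dP$ and $\Delta^dM$ are evaluated on the span of the remaining handles.

\begin{lemma}\label{lemma:sequences}
Suppose that $h=\infty$, or that $h\gg0$ and we are in the oriented setting. There are exact sequences
\begin{gather}
H_2(\Gamma;\Delta^dP)\to(\Delta^dM)_\Gamma\xrightarrow{\ \iota\ }\cre H_2(G),\label{eq:HS}\\
\bigoplus_jW_j\otimes\pi_{2-j}MT\to\cre H_2(G)\to\cre\La^2H_1(G)\to0.\label{eq:Hopf}
\end{gather}
For $d\geq7$, we have $(\Delta^dM)_\Gamma=0$.
\end{lemma}

\begin{proof}
At each vertex, take the bar resolution of $G$ and its coinvariants under the Torelli subgroup. Let $C$ be the total complex of the resulting cube. It is a complex of free $\Z[\Gamma]$-modules.

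A cube of abelian groups with compatible retractions has total homology equal to $\cre$, concentrated in degree zero. By Section \ref{section:P}, this applies to $H_0$ and $H_1$ of the Torelli subgroups. Hence
$$H_0(C)=0,\qquad H_1(C)=\Delta^dP,\qquad H_2(C)=\Delta^dM.$$
By \eqref{eq:GRW} and the coordinate projections of the tori, it also applies to $H_j(G)$ for $j\leq2$. Hence $H_2(C_\Gamma)=\cre H_2(G)$. The hyperhomology spectral sequence of $C$ gives \eqref{eq:HS}.

A torus splits stably into spheres, compatibly with coordinate inclusions. So for $k\geq1$, the $k$th homotopy group of the target of \eqref{eq:GRW} is $\bigoplus_j\La^jA\otimes\pi_{k-j}MT$. Applying $\cre$ to Hopf's sequence $\pi_2\to H_2\to\La^2\pi_1\to0$ gives \eqref{eq:Hopf}. A summand of $\pi_1$ involves at most three handles, and a summand of $\pi_2$ at most four. For $d\geq7$, both $\cre H_2(G)$ and $\Delta^dP$ therefore vanish.
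\end{proof}

\subsection{The degree of the second homology}
We need two further inputs. For $g\geq4$, the group $M_g$ is finitely generated and $(t-1)^3M_g=0$ for every transvection $t$ \cite{Gaifullin}. Also, there is a constant $c$ such that, in large genus, $M_g$ is spanned by the images of the groups $M(U)$ for summands $U$ of genus $c$ \cite{MPW}.

\begin{proposition}\label{prop:degree}
The module $M$ is polynomial of degree at most six.
\end{proposition}

\begin{proof}
Suppose that $X:=(\Delta^7M)_g$ is nonzero for some $g\gg0$. A genus $c$ summand of $V_g\oplus\HH^7$ projects into a genus $2c$ summand of $V_g$. So $X$ is generated by vectors each fixed by a conjugate of $\Gamma:=\Sp_{2(g-2c)}(\Z)$.

Choose a prime $p$ and a simple quotient $T$ of $X\otimes\overline\F_p$. A $p$-power of a transvection acts trivially on $T$. By Mennicke \cite{Mennicke}, the action factors through some $\Sp_{2g}(\Z/p^m)$. A normal $p$-subgroup acts trivially on a simple module, so it factors through $\Sp_{2g}(\F_p)$. By Steinberg \cite{Steinberg}, $T$ is the restriction of a simple algebraic representation. It is self-dual, since $-1$ lies in the Weyl group.

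The module $T$ has a nonzero $\Gamma$-fixed vector. Self-duality gives $T_\Gamma\neq0$, so $X_\Gamma\neq0$. This contradicts Lemma \ref{lemma:sequences}, applied with $2c+7$ marked handles and $d=7$.
\end{proof}

\section{Group homology and abelian cycles}\label{section:cycles}

We now parametrize disjoint cycles by tensors.

\subsection{Disjoint cycles}
Let $U_1,\dots,U_n\subset V_\infty$ be pairwise orthogonal summands of genus at least three. Realizing them by disjoint subsurfaces gives a multilinear map
$$P(U_1)\times\dots\times P(U_n)\to H_n(\I_\infty^1),\qquad(y_1,\dots,y_n)\mapsto y_1*\dots*y_n.$$
Two realizations differ by an element of the Torelli group, so this is well defined. It is anticommutative and unchanged by enlarging the $U_t$. In particular, by supporting $\epsilon$ on fresh handles we get a homomorphism $y\mapsto\epsilon*y$ on all of $P_\infty$.

\begin{lemma}\label{lemma:bracket}
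Let $x^1,\dots,x^n$ be triples of vectors in $V_\infty$ such that entries of different triples are orthogonal. There is a sum of disjoint cycles $\langle x^1,\dots,x^n\rangle\in H_n(\I_\infty^1)$ with the following properties.
\begin{enumerate}
\item It changes sign when two triples are exchanged.
\item With the other triples fixed, it satisfies every linear relation satisfied by $Y(x^t)$.
\item It equals $Y(x^1)*\dots*Y(x^n)$ if the triples lie in orthogonal summands.
\item Its image in $\La^nP_\infty$ is $Y(x^1)\wedge\dots\wedge Y(x^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a triple $x=(x_1,x_2,x_3)$, choose three fresh handles with letters $u_j,u_j'$. For $J\subset\{1,2,3\}$, let $x_J$ have $j$th entry $x_j+u_j$ if $j\in J$ and $-u_j$ otherwise. Then $\sum_JY(x_J)=Y(x)$. The entries of $x_J$ and the $u_j'$ span a summand of genus three.

Use different fresh handles for the different triples. The resulting summands are orthogonal, so we may define
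\begin{equation}\label{eq:bracket}
\langle x^1,\dots,x^n\rangle:=\sum_{J_1,\dots,J_n}Y(x^1_{J_1})*\dots*Y(x^n_{J_n}).
\end{equation}
Fix $t$ and all $J_s$ with $s\neq t$. We can enlarge the $t$th summand inside the orthogonal complement of the others. The sum over $J_t$ then collapses to a single product with $t$th factor $Y(x^t)$. This proves (2), and it shows that the choice of fresh handles for any one triple is irrelevant. The other properties follow from \eqref{eq:bracket}.
\end{proof}

If the entries of $x$ are pairwise orthogonal, then $\langle x,\dots,x\rangle$ is defined. These will be our new classes.

\subsection{Contractions}
Let $Z_{m,n}\subset V^{\otimes m}\otimes V^{\otimes n}$ be the common kernel of the $mn$ contractions of a slot in the first factor with a slot in the second. A tuple $(x_1,\dots,x_m;y_1,\dots,y_n)$ is \emph{orthogonal} if $x_i\cdot y_j=0$ for all $i$ and $j$.

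\begin{lemma}\label{lemma:Z}
For $V=V_\infty$, the group $Z_{m,n}$ is generated by the orthogonal tuples, subject only to additivity in each entry.
\end{lemma}

\begin{proof}
For a set $\mathcal E$ of pairs $(i,j)$, let $U_{\mathcal E}$ be generated by the tuples with $x_i\cdot y_j=0$ for all $(i,j)\in\mathcal E$, modulo additivity. We prove by induction that $U_{\mathcal E}$ is the common kernel of the contractions in $\mathcal E$. This is clear for $\mathcal E=\emptyset$.

Let $\mathcal E'=\mathcal E\cup\{(i,j)\}$. We display only the entries $x=x_i$ and $y=y_j$ of a tuple, writing it as $[x,y]$. Fix $g$, and let $a',b'$ and $a,b$ be the letters of handles $g+1$ and $g+2$. For a generator of $U_{\mathcal E}$ with entries in $V_{g+1}$, put
$$r(x,y):=[x+(x\cdot y)a,\ y-b]+[x,b]-(x\cdot y)[a,y]\in U_{\mathcal E'}.$$
This is additive in every entry except possibly $y$. If $x\cdot u=0$, then $r(x,u)=[x,u]$ and $r(x,y+u)=r(x,y)+[x,u]$. So the defect
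$$\delta(x;y,y'):=r(x,y+y')-r(x,y)-r(x,y')$$
is additive in $x$, and it vanishes if $x$ is orthogonal to $y$ or to $y'$. For entries in $V_g$ and $k=x\cdot y$, we get
$$\delta(x;y,y')=\delta(x;y+b',y')=\delta(x-ka';y+b',y')+\delta(ka';y+b',y')=0.$$

Thus $r$ respects all relations among tuples in $V_g$, and it fixes the tuples with $x\cdot y=0$. Since $g$ was arbitrary, $U_{\mathcal E'}\to U_{\mathcal E}$ is injective. Finally, in $U_{\mathcal E}$ we have $r(x,y)=[x,y]-(x\cdot y)[a,b]$. So an element with vanishing $(i,j)$ contraction equals its image under $r$ for large $g$, and lies in $U_{\mathcal E'}$.
\end{proof}

A \emph{$k$-matching} is a set of $k$ disjoint pairs $(i,j)$. Let $F_k\subset V^{\otimes(m+n)}$ be the common kernel of the contractions along all $(k+1)$-matchings, so that $F_0=Z_{m,n}$.

\begin{lemma}\label{lemma:filtration}
Let $V=V_g$ with $g\gg0$. Then orthogonal tuples span $Z_{m,n}$, and contraction gives
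$$F_k/F_{k-1}\cong\bigoplus_{k\text{-matchings}}Z_{m-k,n-k}.$$
\end{lemma}

\begin{proof}
The displayed map is injective by definition. For $V_\infty$ it is surjective: insert the letters of $k$ fresh handles into the slots of a matching. Together with Lemma \ref{lemma:Z}, this shows that the cokernels in both assertions are polynomial modules with zero limit. They are negligible by Lemma \ref{lemma:poly}(2).
\end{proof}

\section{Cohomology classes not detected by $B_3$}\label{section:SW}

The goal of this section is Theorem \ref{thmC}. We first construct the cohomology classes, and then cycles on which they are nonzero.

\subsection{Index bundles}
Let $I$ be a set of two or three letters from distinct handles, and put $\bar e_I:=\prod_{e\in I}\bar e\in B_3$. Let $G_I\subset\Mod_g^1$ be the subgroup fixing $q$ and the coordinate functions $V_g\to\Z$ of the letters in $I$. It contains $\I_g^1$.

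Consider the universal bundle $\pi\colon E\to BG_I$. The fixed data extend uniquely to a vertical spin structure and a map $E\to(S^1)^I$, both trivial over the distinguished disk. Collapsing to the smash product gives $\phi\colon E\to S^{|I|}$. Let $u$ generate $\widetilde{KO}{}^2(S^{|I|})$, which is $\Z$ for $|I|=2$ and $\Z/2$ for $|I|=3$. Using the Gysin map of the spin orientation \cite{ABS}, define
$$\alpha_I:=\pi_!\,\phi^*u\in KO^0(BG_I).$$
Its Stiefel--Whitney classes $w_n(\alpha_I)$ are compatible with adding handles. Let $\rho_I\colon B_3\to\F_2$ be the restriction of $w_1(\alpha_I)$ to $\I_g^1$.

\begin{lemma}\label{lemma:SW}
These classes have the following properties.
\begin{enumerate}
\item The value of $w_n(\alpha_I)$ on a disjoint cycle $\{y_1,\dots,y_n\}$ is $\prod_t\rho_I(\sigma(y_t))$.
\item On $B_{|I|}$, the functional $\rho_I$ is the coefficient of $\bar e_I$.
\item The class $\alpha_I$ is constant on the subgroup supported away from any one handle of $I$.
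\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $\phi$ to be constant on a planar region joining the distinguished disk to the boundaries of the supports. Over the $n$-torus, $\phi^*u$ is then a sum of classes supported in the $n$ subsurfaces and in their complement. The complement contributes a constant to $\alpha_I$. The $t$th subsurface contributes a class pulled back from the $t$th circle. If $\theta_t$ generates $H^1$ of that circle, the total Stiefel--Whitney class is therefore $\prod_t(1+\rho_I(\sigma(y_t))\theta_t)$. The same decomposition gives (3), since $\phi$ can then be chosen constant on the support.

For (2), first let $|I|=3$. Then $u$ is $\eta$ times the generator of $\widetilde{KO}{}^3(S^3)$. So the value of $w_1(\alpha_I)$ on $y$ is the mod $2$ degree of $\phi$ on the mapping torus of $y$. This is the $I$-coefficient of $\tau(y)$.

Now let $|I|=2$, and let $y$ be the twist about the boundary of a subsurface $S$. Take $\phi$ constant on the twisting annulus. On both sides of this annulus, the bundle over the circle is a product. Since $S$ makes one full turn relative to its complement, its spin structure is twisted by the M\"obius line bundle $\ell$. Hence $\alpha_I$ is a constant plus $\deg(\phi|_S)(\ell-1)$. For a symplectic basis $c_i,d_i$ of $H_1(S)$, this degree is the $I$-coefficient of $\sum c_i\wedge d_i$. Since $\sigma(y)=\sum\bar c_i\bar d_i$ and such elements span $B_2$ \cite{BCJ}, this proves (2).
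\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Let $G$ be one of the four groups. Call $I$ \emph{allowed} if it satisfies the following conditions: $|I|=2$ when $G$ is $\K_g^1$ or $\HK_g^1$, and $I$ contains some $b_i$ when $G$ is $\HI_g^1$ or $\HK_g^1$. The table in Theorem \ref{thmC} counts the allowed sets.

Fix an allowed $I$. By \cite{BCJ} and \cite[Theorem A]{Holden} in genus three, there is $y_1\in G$ supported on three handles with $\sigma(y_1)=\bar e_I$. Since $g\geq3n$, we can take copies $y_2,\dots,y_n$ on further disjoint triples of handles. For $e\in I$, let $e^t$ be the corresponding letter in the $t$th copy.

Given subsets $J_2,\dots,J_n\subset I$, there is $\varphi\in\mathcal H_g^1$ that fixes the letters of $I$, sends $e^t$ to $e^t+e$ for $e\in J_t$, and fixes the other $e^t$. Indeed, this can be done by a matrix preserving the spans of both the $a_i$ and the $b_i$, and all such symplectic matrices come from $\mathcal H_g^1$ \cite{Hirose}. Choose one $\varphi$ for each tuple of subsets. As $\mathcal H_g^1$ normalizes $G$, we can define
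$$\xi_I:=\sum_\varphi\varphi_*\{y_1,\dots,y_n\}\in H_n(G;\F_2).$$
We have $\sigma(\varphi y_1\varphi^{-1})=\bar e_I$. For $t\geq2$, the element $\sigma(\varphi y_t\varphi^{-1})$ depends only on $J_t$, and
$$\sum_{J_t}\sigma(\varphi y_t\varphi^{-1})=\prod_{e\in I}\bigl(\overline{e^t}+\overline{e^t+e}\bigr)=\bar e_I.$$
So $\sigma_*\xi_I$ is the $n$th Pontryagin power of a degree one class in an abelian group, and is zero. On the other hand, Lemma \ref{lemma:SW}(1) shows that $w_n(\alpha_{I'})$ takes the value $\rho_{I'}(\bar e_I)$ on $\xi_I$. This matrix is unitriangular by Lemma \ref{lemma:SW}(2). Hence the classes $w_n(\alpha_I)$ for allowed $I$ are independent modulo $\im\sigma^*$.

For the last assertion, let $|I|=3$ and let $x$ be the triple of its letters. Let $\zeta_I^n:=\langle x,\dots,x\rangle$, with $n$ entries. By \eqref{eq:bracket} and Lemma \ref{lemma:SW},
\begin{equation}\label{eq:dual}
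w_n(\alpha_{I'})(\zeta_I^n)=\delta_{I,I'}\qquad\text{for }|I'|=3.
\end{equation}
Applying the coproduct of a torus to each term of \eqref{eq:bracket}, we see that the mod $2$ coproduct of $\zeta_I^n$ is
$$\sum_j\binom nj\,\zeta_I^j\otimes\zeta_I^{n-j}.$$
If $n$ is a power of $2$, then $\zeta_I^n$ is primitive in $H_n(\I_\infty^1;\F_2)$. It therefore comes from a primitive class in some finite genus. Permuting and rotating handles, we obtain such classes for all $I$ once $g\gg0$. Cup products of positive degree classes vanish on primitive classes, so \eqref{eq:dual} completes the proof. \qed

\section{Relations among disjoint cycles}\label{section:relations}

Let $N_g:=\ker(M_g\to\La^2P_g)$. In this section we bound the part of $N_g$ that lies in $\D_g$. A family of abelian groups is \emph{small} if it can be generated by $O(g^2)$ elements. Smallness passes to subquotients, to extensions, and to the homology of a fixed finite group in a fixed degree.

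\begin{proposition}\label{prop:relations}
For $g\gg0$, the group $N_g\cap\D_g$ is a finite $2$-group generated by $\binom{2g}3+O(g^2)$ elements.
\end{proposition}

The proposition will follow from Lemmas \ref{lemma:K0} and \ref{lemma:K1}. Write $V=V_g$ and $Z=Z_{3,3}$. Let $\Pi:=S_3\wr S_2\subset S_6$ act on $V^{\otimes6}$ by permutations, twisted by the sign character. By Lemmas \ref{lemma:bracket} and \ref{lemma:Z}, the classes $\langle x,y\rangle$ define a homomorphism
$$f\colon Z_\Pi\to M_\infty.$$
Let $\tilde\Lambda$ be the quotient of $P_g'\otimes P_g'$ by the elements $y\otimes y'+y'\otimes y$. There are natural maps
$$Z_\Pi\to(V^{\otimes6})_\Pi\to\tilde\Lambda\to\La^2P_g'.$$
Let $K_0\subset K_1\subset K_2\subset Z_\Pi$ be the kernels of the maps to the three successive terms.

\subsection{Symmetry relations}
Let $\Pi_k\subset\Pi$ be the stabilizer of a $k$-matching. The groups $\Pi_1$ and $\Pi_2$ have orders $8$ and $4$, and $\Pi_3\cong S_3\times S_2$.

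\begin{lemma}\label{lemma:K0}
The group $K_0$ is a small $2$-group.
\end{lemma}

\begin{proof}
It is a quotient of $H_1(\Pi;V^{\otimes6}/Z)$. By Lemma \ref{lemma:filtration}, this coefficient module is filtered by modules induced from $\Pi_1$, $\Pi_2$, and $\Pi_3$. The last is induced from a copy of $\Z$ on which $S_3$ acts trivially. Shapiro's lemma shows that the first homology has no odd torsion.

Single contractions embed $V^{\otimes6}/Z$ into $\operatorname{Ind}_{\Pi_1}^\Pi V^{\otimes4}$. The image contains $\operatorname{Ind}_{\Pi_1}^\Pi Z_{2,2}$, so the cokernel is small. It remains to show that $H_1(\Pi_1;V^{\otimes4})$ is small.

The group $\Pi_1=S_2\wr S_2$ permutes the monomials $(e_1,e_2;e_3,e_4)$ in the letters, up to sign. Only $O(g^2)$ monomials involve at most two distinct letters. Any other monomial with nontrivial stabilizer is equivalent to some $(e,e;e',e'')$. Its stabilizer is $S_2$, acting by the sign character, and $H_1(S_2;\Z_{\mathrm{sign}})=0$.
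\end{proof}

\subsection{Slide relations}
We next account for the remaining relation in $P_g'$.

\begin{lemma}\label{lemma:K1}
The group $f(K_1)$ is small.
\end{lemma}

\begin{proof}
Square brackets will denote classes of tensors in coinvariants. Define
$$s(x,y;u,v,w):=[x,x,y;u,v,w]-[x,y,y;u,v,w]\in(V^{\otimes6})_\Pi.$$
By antisymmetry, $s$ is additive in each entry, killed by $2$, and invariant under $S_2\times S_3$. By Section \ref{section:P}, its image is the kernel of $(V^{\otimes6})_\Pi\to\tilde\Lambda$. Let
$$c\colon(V^{\otimes6})_\Pi\to(V^{\otimes4})_{\Pi_1}$$
be induced by the single contractions. Then $K_1/K_0$ embeds in $\im s\cap\ker c$.

For an orthogonal tuple, the formula for $s$ defines an element of $K_1$ that is killed by $f$, by Lemma \ref{lemma:bracket}(2). Such tuples span $Z_{2,3}$. In view of Lemma \ref{lemma:K0}, it suffices to show that $(\im s\cap\ker c)/s(Z_{2,3})$ is small. This is a quotient of the kernel of
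$$cs\colon\bigl((V^{\otimes5}/Z_{2,3})\otimes\F_2\bigr)_{S_2\times S_3}\to(V^{\otimes4})_{\Pi_1}.$$

In computing $cs$, the two contractions with a repeated entry cancel. What is left is the sum of six terms of the form $(x\cdot u)[y,y;v,w]$. So $cs$ factors as
$$\bigl((V^{\otimes5}/Z_{2,3})\otimes\F_2\bigr)_{S_2\times S_3}\to V/2\otimes\operatorname{Sym}^2(V/2)\to(V^{\otimes4})_{\Pi_1},$$
where the first map is contraction and the second is $y\otimes vw\mapsto[y,y;v,w]$.

By Lemma \ref{lemma:filtration}, $V^{\otimes5}/Z_{2,3}$ embeds in the sum of six copies of $V^{\otimes3}$ with small cokernel. The first map is obtained from this embedding by reducing mod $2$ and taking coinvariants, so its kernel is small. The second map sends the basis elements $e\otimes e'e''$ with $e'\neq e''$ to generators of distinct $\Z/2$ summands. There are $O(g^2)$ other basis elements, so its kernel is also small.
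\end{proof}

\subsection{Proof of Proposition \ref{prop:relations}}
By Proposition \ref{prop:degree} and Lemma \ref{lemma:poly}, we may work in $M_\infty$. There $\D_g\subset f(Z_\Pi)+\epsilon*P_g$. Since $\La^2P_g=\La^2P_g'\oplus(P_g'/2)$, we get
$$N_g\cap\D_g\subset f(K_2)+\langle\epsilon*\epsilon\rangle.$$
The group $K_2/K_1$ embeds in $\ker(\tilde\Lambda\to\La^2P_g')$. This kernel is a quotient of $P_g'/2$, through $y\mapsto y\otimes y$, and so is generated by $\binom{2g}3+O(g^2)$ elements. Lemma \ref{lemma:K1} now gives the bound on generators. Finally, $K_0$ is a finite $2$-group, while $K_1/K_0$ and $K_2/K_1$ are killed by $2$. \qed

\section{Generators for the second homology}\label{section:generators}

We next show that disjoint cycles come close to generating $L=\ker\psi$.

\begin{proposition}\label{prop:generators}
The module $L/\D$ is polynomial of degree at most two, and $(L/\D)\otimes\Z[\frac12]$ is negligible.
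\end{proposition}

Two preliminary calculations are needed for the second assertion.

\subsection{Homology of the symplectic group}
In this subsection, $R=\Z[\frac12]$, $\Sp=\Sp_\infty(\Z)$, and $V=V_\infty\otimes R$. Recall that $H_1(\Sp)=0$ and $H_2(\Sp)=\Z$. The following is a low-degree calculation of the kind treated in general by Djament \cite{Djament}; we give a direct proof.

\begin{lemma}\label{lemma:Sp}
We have:
\begin{enumerate}
\item $H_*(\Sp;\La^jV)=0$ for odd $j$;
\item $H_1(\Sp;\La^2V)=H_1(\Sp;\La^4V)=0$; and
\item $H_2(\Sp;\La^2V)$ is generated by the classes $z\otimes(a_1\wedge b_1)$, where $z$ is a degree two class of the symplectic group of the other handles.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds in each finite genus, because the central element $-1$ acts by $-1$.

For a lattice $B$, let $\mathcal G(B)$ be the symmetric monoidal groupoid of pairs $(U,\mu)$, where $U$ is a unimodular symplectic lattice and $\mu\colon B^*\to U$ is linear. Pulling back the form defines an additive invariant $c(U,\mu)\in\La^2B$, which takes every value. We claim that
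$$\mathcal G(B)\to\mathcal G(0)\times\La^2B$$
is an equivalence after group completion.

By passing to retracts, we may assume that $B$ has even rank. Choose a unimodular $c_0$. The objects with $c=c_0$ are the orthogonal sums $(B^*,c_0)\oplus U'$. So forgetting $\mu$ identifies the homology of this part of $\mathcal G(B)$ with that of $\mathcal G(0)$, once $(\HH,0)$ is inverted. Objects with $c=0$ act compatibly with this identification, hence invertibly. Every object is a summand of one with $c=0$, as we see by adding a copy with the form negated. The group completion theorem \cite{MS} proves the claim over $c_0$, and translation proves it over all of $\La^2B$.

Apply this degreewise to a simplicial lattice $B_\bullet$ realizing $K(\Z^n,1)$. Group completion commutes with realization. After inverting $2$, the space $|\La^2B_\bullet|$ is the antisymmetric part of $|B_\bullet\otimes B_\bullet|=K(\Z^n\otimes\Z^n,2)$. Taking the Koszul sign into account, we get
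\begin{equation}\label{eq:Jacobi}
H_*(V_\infty^n\rtimes\Sp;R)\cong H_*\Bigl(B\Sp\times\prod_{1\leq i\leq j\leq n}\mathbb{CP}^\infty;R\Bigr).
\end{equation}
This respects the coordinate projections of $\Z^n$ and the projection to $B\Sp$.

Let $n$ be even, and take the summand of \eqref{eq:Jacobi} killed by each of the $n$ projections that forget a coordinate. On the left, the lowest row of the Hochschild--Serre spectral sequence is $H_*(\Sp;V^{\otimes n})$, at height $n$. On the right, we get $H_*(\Sp;R)$ tensored with a free module in even degrees $\geq n$, whose basis in degree $n$ is the set of perfect matchings. Hence $H_1(\Sp;V^{\otimes n})=0$, which proves (2) for $\La^2V$.

Next, $H_1(\Sp;\La^4V)$ is a quotient of $H_1(\Sp\times S_4;V^{\otimes4}\otimes\mathrm{sign})$. By what we just proved, this is $H_1(S_4;(V^{\otimes4})_{\Sp}\otimes\mathrm{sign})$. It vanishes because the coefficients are induced from the stabilizer of a perfect matching, which is a $2$-group.

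For (3), take $n=1$. The odd rows vanish and the bottom row splits off. The generator of $H^2(\mathbb{CP}^\infty;R)$ restricts on the fiber to a unit multiple of the symplectic form. So $H_4$ of the fiber maps onto the summand $H_4(\mathbb{CP}^\infty;R)$. It follows that $H_2(\Sp;\La^2V)\cong H_2(\Sp;R)\cong R$. Contraction sends $z\otimes(a_1\wedge b_1)$ to $z$, and these classes span $H_2(\Sp;R)$ by homological stability. A surjection $R\to R$ is an isomorphism, so (3) follows.
\end{proof}

\begin{lemma}\label{lemma:constant}
We have $(M_\infty)_{\Sp}\otimes R=0$ and $(L_\infty)_{\Sp}\otimes R=0$.
\end{lemma}

\begin{proof}
All coefficients are in $R$. By Lemma \ref{lemma:Sp}(1), the Hochschild--Serre spectral sequence gives an exact sequence
$$H_3(\Mod_\infty^1)\to H_3(\Sp)\to(M_\infty)_{\Sp}\to H_2(\Mod_\infty^1)\to H_2(\Sp).$$
The last map is injective, since $H_2(\Mod_\infty^1;\Z)\cong\Z$ is detected by the signature.

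The group $H_3(\Sp)$ is a quotient of $\pi_3(B\Sp^+)\otimes R\cong K_3(\Z)\otimes R\cong\Z/3$ (see \cite[Corollary 3.6]{FGV}). Consider a cyclic triple branched cover of the sphere, of large genus $g$ prime to $3$. The second Chern class of the action of $\Z/3$ on its complex first homology is $-g$ times a generator of $H^4(\Z/3;\Z)$. This class is pulled back from a torsion class of the symplectic group, so $H_3(\Z/3)\to H_3(\Sp)$ is nonzero. By Harer stability, the first map in our sequence is onto. Thus $(M_\infty)_{\Sp}=0$.

Let $C$ be the cokernel of $\psi$. By Lemma \ref{lemma:psi}(3), it is a trivial module generated by $a_1\wedge b_1\wedge a_2\wedge b_2$. Tensoring this wedge with classes of the symplectic group of the other handles shows that $H_2(\Sp;\La^4V)\to H_2(\Sp;C)$ is onto. Lemma \ref{lemma:Sp}(2) then gives $H_1(\Sp;\im\psi)=0$. Hence $(L_\infty)_{\Sp}$ injects into $(M_\infty)_{\Sp}$.
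\end{proof}

\subsection{Proof of Proposition \ref{prop:generators}}
Use Section \ref{section:partial} with $h=\infty$ and exactly $d$ marked handles. We will prove that $(\Delta^d(L/\D))_\Gamma\otimes R=0$ in two cases:
\begin{enumerate}
\item[(a)] $d\geq3$, with $\Gamma=\Theta_\infty$ and $R=\Z$; and
\item[(b)] $d\in\{1,2\}$, with $\Gamma=\Sp_\infty(\Z)$ and $R=\Z[\frac12]$.
\end{enumerate}
Lemma \ref{lemma:constant} supplies the case $d=0$ of (b). The proposition then follows from Proposition \ref{prop:degree} and Lemma \ref{lemma:poly}(3), by descending induction on $d$.

Tensor everything with $R$, and let $J$ be the image of $\D$ in $(\Delta^dM)_\Gamma$. Put $W:=W_4$ in case (a) and $W:=W_4\oplus W_2$ in case (b).

\medskip
\noindent\emph{Step 1: the sequence $0\to(\Delta^dL)_\Gamma\to(\Delta^dM)_\Gamma\xrightarrow{\psi}W\to0$ is exact.}
By Lemmas \ref{lemma:psi}(3) and \ref{lemma:poly}(1), we have
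\begin{equation}\label{eq:ses}
0\to\Delta^dL\to\Delta^dM\to\bigoplus_jW_j\otimes\La^{4-j}V_\infty\to0.
\end{equation}
The coinvariants of the last term are $W$. In case (b), its first homology vanishes by Lemma \ref{lemma:Sp}.

In case (a), the last term is $W_4\oplus(W_3\otimes V_\infty)$, and we show that \eqref{eq:ses} splits over $\Gamma$. By Lemma \ref{lemma:psi}(2), each basis vector of $W_4$ lifts to a class supported on the marked handles. Such a class is fixed by $\Gamma$.

The group $W_3$ vanishes unless $d=3$. In that case let $S$ carry the marked handles, and lift a basis vector of $W_3$ to $y\in\I(S)$. Consider the map $\nu(y\otimes-)$ on $H_1(U\Sigma')$. It is equivariant for the mapping class group of the unmarked handles, whose Torelli subgroup acts trivially on the target. A genus one bounding pair map changes winding numbers by two, so our map kills twice the fiber class. Modulo twice the fiber class, the kernel of the spin structure $H_1(U\Sigma')\to\Z/2$ is $\Gamma$-equivariantly isomorphic to $V_\infty$. Lemma \ref{lemma:psi}(2) shows that this gives the required splitting.

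\medskip
\noindent\emph{Step 2: the kernel of $\iota$ lies in $J$.}
In case (a), $\Delta^dP=W_3$ is free abelian with trivial action. In case (b), $\Delta^dP=\bigoplus_jW_j\otimes\La^{3-j}V_\infty$, and Lemma \ref{lemma:Sp} applies. In both cases, $H_2(\Gamma;\Delta^dP)$ is generated by classes $z\otimes y$. Here $y$ is a Torelli element supported on finitely many handles, and $z$ is a degree two class of the subgroup of $\Gamma$ acting on the other unmarked handles.

Let $G'$ be the preimage of that subgroup in the mapping class group of those handles. Compare Hochschild--Serre spectral sequences along $\Z\times G'\to G(A)$, where $\Z$ is sent to the powers of $y$. We find that $d_2(z\otimes y)$ is, up to sign, the disjoint cycle of $y$ with a representative of $d_2z$. Now apply \eqref{eq:HS}.

\medskip
\noindent\emph{Step 3: the groups $J$ and $(\Delta^dM)_\Gamma$ have the same image in $\cre\La^2H_1(G)$.}
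Write $P_\Gamma$ for the coinvariants of $P(A\oplus V_\infty)$. Both images lie in the image of $\La^2P_\Gamma$, so it suffices to show that $\D$ maps onto $\La^2P_\Gamma$. The element $\epsilon\wedge y$ is the image of $\epsilon*y$.

Given triples $x$ and $y$, choose nine fresh handles with letters $a_{ij},b_{ij}$. Put
$$x_i':=x_i+\sum_ja_{ij}\qquad\text{and}\qquad y_j':=y_j-\sum_i(x_i\cdot y_j)\,b_{ij}.$$
The tuple $(x';y')$ is orthogonal. Each term of $Y(x')-Y(x)$ or $Y(y')-Y(y)$ is a multiple of some $Y(e,v,w)$, where $e$ is an unmarked letter whose handle does not occur in $v$ or $w$. Let $e'$ be a fresh letter of the same type. There is an element of $\Theta_\infty$ sending $e'$ to $e'+e$ and fixing $v$ and $w$. So $Y(e,v,w)=0$ in $P_\Gamma$. Hence $\langle x',y'\rangle\in\D$ maps to $Y(x)\wedge Y(y)$.

\medskip
\noindent\emph{Step 4: counting.}
Let $K$ be the kernel of $\cre H_2(G)\to\cre\La^2H_1(G)$. We have $\pi_{-2}MT=\Z$ and $|\pi_{-1}MT|\leq2$. In case (b), we also have $\pi_0MT\otimes R=R$ and $\pi_1MT=H_1(\Mod_\infty^1)=0$. By \eqref{eq:Hopf}, $K$ is a quotient of $W\oplus F$, where $F$ is finite. Here $F=0$ unless $d=3$, in which case $|F|\leq|W_3/2|=2^8$.

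Put $K':=K\cap\im\iota$. By Step 3, $\im\iota=\iota J+K'$. Since $\psi$ vanishes on $J$, Step 2 shows that it descends to $\im\iota$. It then maps $K'$ onto the free module $W$. Comparing ranks, we see that the torsion of $K$ is a quotient of $F$ and contains $\ker(\psi|_{K'})$. Hence this kernel is zero unless $d=3$, when its order is at most $2^8$.

For $d=3$, consider the eight sets $I$ with one letter from each marked handle. The classes $\zeta_I^2$ lie in $\D$ and map to zero in $\La^2P$. So their images lie in $\ker(\psi|_{K'})$. The classes $w_2(\alpha_I)$ are defined on $G(A)$, and they descend to $\cre H_2(G)$ by Lemma \ref{lemma:SW}(3). By \eqref{eq:dual}, the eight images generate a group of order at least $2^8$.

In every case, therefore, $\ker(\psi|_{K'})\subset\iota J$. Steps 2 and 3 give $\ker\psi=J$ in $(\Delta^dM)_\Gamma$. By Step 1, $(\Delta^d(L/\D))_\Gamma=0$. \qed

\section{The second homology group}\label{section:final}

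We finish by assembling the proofs of Theorems \ref{thmA} and \ref{thmB}.

\subsection{Proof of Theorem \ref{thmA}}
Let $g\gg0$. By \cite{MP}, the group $N_g$ is torsion. Since $\La^4V_g$ is torsion-free, $N_g\subset L_g$. By Proposition \ref{prop:generators} and Lemma \ref{lemma:poly}(2), $L_g/\D_g$ is a small finite $2$-group. Together with Proposition \ref{prop:relations}, this shows that $N_g$ is a finite $2$-group generated by $\binom{2g}3+O(g^2)$ elements.

There are $8\binom g3$ sets $I$ of three letters from distinct handles. Formula \eqref{eq:bracket} for $\zeta_I^2$ uses only six further handles, so $\zeta_I^2$ lies in $M_g\subset M_\infty$. By Lemma \ref{lemma:bracket}, it lies in $N_g$ and satisfies $2\zeta_I^2=0$. By \eqref{eq:dual}, these classes split the map
$$\bigl(w_2(\alpha_I)\bigr)_I\colon M_g\to(\Z/2)^{8\binom g3}.$$
Let $M_g'$ be its kernel and put $E_g:=N_g\cap M_g'$. Then $N_g=(\Z/2)^{8\binom g3}\oplus E_g$. Since $\binom{2g}3-8\binom g3=O(g^2)$, the $2$-group $E_g$ is generated by $O(g^2)$ elements. This proves the decomposition and the exact sequence.

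Let $X$ be the quotient of $M$ by the span of all abelian cycles. By Proposition \ref{prop:generators} and Lemma \ref{lemma:psi}(3), the symplectic group acts trivially on $X_\infty\otimes\Z[\frac12]$. This module vanishes by Lemma \ref{lemma:constant}. So $X_g$ is a finite $2$-group for $g\gg0$. \qed

\medskip
The bound on $E_g$ has the right order. For a set $I=\{e,e'\}$ of letters from distinct handles, take $x=(e,e,e')$. Then $\langle x,x\rangle\in E_g$, and by Lemma \ref{lemma:SW} these $4\binom g2$ classes are dual to the corresponding classes $w_2(\alpha_I)$.

\subsection{Dimension counting}
It remains to prove Theorem \ref{thmB}.

\begin{proof}[Proof of Theorem \ref{thmB}]
The group $\gamma_2/\gamma_3$ is free abelian of rank $\frac43g^4+O(g^2)$ \cite{Hain,FMS}. So the image $\overline M_g$ of $M_g$ is a direct summand of $\La^2P_g$. We have $(\La^2P_g)/2=\La^2B_3$ and $\dim B_3=\frac13(4g^3+5g+3)$. Hence
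$$\dim\overline M_g/2=\binom{\dim B_3}2-\tfrac43g^4+O(g^2)=\tfrac89g^6+\tfrac89g^4+\tfrac23g^3+O(g^2).$$
By Theorem \ref{thmA}, the kernel of $M_g/2\to\overline M_g/2$ has dimension $\frac43g^3+O(g^2)$. Since $\overline M_g$ is a direct summand, $\overline M_g/2$ injects into $\La^2B_3\subset H_2(B_3;\F_2)$. Finally, the universal coefficient theorem shows that $M_g/2$ has codimension $\dim B_2=O(g^2)$ in $H_2(\I_g^1;\F_2)$. Dualizing gives both assertions.
\end{proof}

\end{document}
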